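\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\bS}{\mathbf S}
\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bu}{\mathbf u}
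\newcommand{\bw}{\mathbf w}
\newcommand{\bphi}{\boldsymbol\phi}
\DeclareMathOperator{\rg}{rg}

\begin{document}

\title{On blowup of wave maps at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq3$, the wave maps equation from $\R^{1+d}$ into $\Sph^d$ has an explicit self-similar blowup solution. We prove that it is asymptotically stable, without symmetry assumptions, in the scaling-critical Besov space $B^{d/2}_{2,1}\times B^{d/2-1}_{2,1}$. This is sharp. The statement is false for every summation index larger than $1$, and in particular in $H^{d/2}\times H^{d/2-1}$, where arbitrarily small smooth perturbations change the blowup profile by a fixed Lorentz boost. For co-rotational maps we prove stability in $H^{d/2}\times H^{d/2-1}$ in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $d\geq3$. A wave map $U:\R^{1+d}\to\Sph^d\subset\R^{d+1}$ is a critical point of the action $\int\Q(U,U)\,dt\,dx$, where $\Q(u,v):=\partial_tu\cdot\partial_tv-\sum_j\partial_ju\cdot\partial_jv$. With $\Box:=\partial_t^2-\Delta$, the Euler--Lagrange equation is
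\begin{equation}\label{WM}
\Box U+\Q(U,U)U=0.
\end{equation}
We write $U[t]:=(U(t),\partial_tU(t))$, and initial data always take values in the tangent bundle of $\Sph^d$. The equation is invariant under dilations, and the spaces
\[
\cB_q:=B^{d/2}_{2,q}\times B^{d/2-1}_{2,q},\qquad 1\leq q\leq\infty,
\]
are critical for this scaling. They increase with $q$, and $\cB_2=H^{d/2}\times H^{d/2-1}$. The smallest one, $\cB_1$, contains $H^\sigma\times H^{\sigma-1}$ for every $\sigma>\frac d2$.

\subsection{Co-rotational wave maps}
A map of the form $U=(\sin\psi\,\frac xr,\cos\psi)$, with $r=|x|$ and $\psi=\psi(t,r)$, is called co-rotational. We describe it by the vector field $\Psi:=\psi\frac xr$, and we call fields of this form equivariant. Eq.~\eqref{WM} becomes
\begin{equation}\label{corot}
\Box\Psi=\cN(\Psi):=\frac{d-1}{2r^2}\big(2\psi-\sin2\psi\big)\frac xr .
\end{equation}

\subsection{Self-similar solutions}
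Eq.~\eqref{WM} has the solution \cite{Sha,TS,BB}
\[
U_*(t,x)=u_*\Big(\frac x{1-t}\Big),\qquad u_*(y):=\frac{\big(2\sqrt{d-2}\,y,\ d-2-|y|^2\big)}{d-2+|y|^2},
\]
which breaks down at $(1,0)$. It is co-rotational, with angle $\psi^1$, where $\psi^T(t,r):=2\arctan\frac r{\sqrt{d-2}(T-t)}$. We denote the corresponding field by $\Psi_*$. For small $\Theta=(M,\beta)\in\mathfrak{so}(d+1)\times\R^d$, let
\[
U_\Theta(t,x)=u_\Theta\Big(\frac x{1-t}\Big):=e^MU_*\big(\Lambda_\beta(t-1,x)+(1,0)\big),
\]
where $\Lambda_\beta$ is the Lorentz boost with rapidity $\beta$. The derivatives of $u_\Theta$ with respect to the components of $\Theta$ are linearly independent at $\Theta=0$. Hence the profile $u_\Theta$ determines a small $\Theta$.

\subsection{The main results}
Let $\B_R\subset\R^d$ be the open ball of radius $R$ about the origin, $\B:=\B_1$, and
\[
\cC_{T,X}:=\{(t,x):0\leq t<T,\ |x-X|<T-t\}.
\]
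For a function $U$ on this cone we set
\[
\mathbf U^{T,X}(t)(y):=\big(U,(T-t)\partial_tU\big)\big(t,X+(T-t)y\big),\qquad y\in\B.
\]
Strong solutions are introduced in Definition \ref{strong}. They include all smooth solutions.

\begin{theorem}\label{main}
Let $d\geq3$. There exist $\delta_0,\epsilon_0,C>0$ such that for all initial data with
\[
\delta:=\|U[0]-U_*[0]\|_{\cB_1(\B_2)}\leq\delta_0
\]
there are parameters with $|T-1|+|X|+|\Theta|\leq C\delta$ for which the following statements hold.
\begin{enumerate}
\item There is a unique strong solution $U$ in $\cC_{T,X}$. It is smooth if the data are.
\item The norm $\|\mathbf U^{T,X}(t)-U_\Theta[0]\|_{\cB_1(\B)}$ is at most $C\delta$ for all $t\in[0,T)$ and tends to $0$ as $t\to T$.
\item If $|T'-1|+|X'|\leq\epsilon_0$ and the data have a strong solution in $\cC_{T',X'}$ with $\sup_{t<T'}\|U(t,X'+(T'-t)\,\cdot)-u_*\|_{L^2(\B)}\leq\epsilon_0$, then $(T',X')=(T,X)$.
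\end{enumerate}
\end{theorem}

Since $B^{d/2}_{2,1}\subset L^\infty$, the solution has no limit at $(T,X)$. One would like to have the same theorem in the critical Sobolev space. This is impossible.

\begin{theorem}\label{sharp}
Let $d\geq3$. There exists $c>0$ such that for every $|\Theta|\leq c$ there is a sequence of smooth initial data $U_n[0]$ with the following properties.
\begin{enumerate}
\item $U_n[0]\to U_*[0]$ in $\cB_q(\B_2)$ for every $q>1$.
\item Theorem \ref{main} applies to each $U_n[0]$, and the limiting profile is exactly $u_\Theta$.
\end{enumerate}
\end{theorem}

By part (3) of Theorem \ref{main}, no other choice of the blowup point repairs this. Thus Theorem \ref{main} is false if $\delta$ is measured in $\cB_q$ with $q>1$. The obstruction involves only rotations and boosts, and it is absent in the co-rotational class.

\begin{theorem}\label{radial}
Let $d\geq3$. There exist $\delta_0,C>0$ such that for all equivariant data with $\delta:=\|\Psi[0]-\Psi_*[0]\|_{\cB_2(\B_2)}\leq\delta_0$ there are a time $T$ with $|T-1|\leq C\delta$ and a solution $\Psi$ of \eqref{corot} in $\cC_{T,0}$ with the following properties.
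\begin{enumerate}
\item The norm $\|\boldsymbol\Psi^{T,0}(t)-\Psi_*[0]\|_{\cB_2(\B)}$ is at most $C\delta$ and tends to $0$ as $t\to T$.
\item $\int_0^T\sup_{0<r<T-t}r^{-1}|\psi(t,r)-\psi^T(t,r)|^2\,dt\leq C\delta^2$.
\end{enumerate}
The solution is unique among those for which $\boldsymbol\Psi^{T,0}$ is continuous in $H^1\times L^2$ and $\sup_rr^{-1}\psi^2\in L^1_{\rm loc}[0,T)$.
\end{theorem}

\begin{remark}
By the Hankel transform, the $H^\sigma$ norm of $\Psi$ on a ball in $\R^d$ is equivalent to that of $r^{-1}\psi$ on the corresponding ball in $\R^{d+2}$. So Theorem \ref{radial} lowers the regularity $\frac{d+3}2$ required in \cite{CDG} to $\frac d2$.
\end{remark}

\begin{remark}
We do not claim a rate of convergence. We also leave open whether all small non-symmetric perturbations in $\cB_2$ still lead to blowup of some kind.
\end{remark}

\subsection{Related results}
Co-rotational stability of $U_*$ was proved for $d=3$ in \cite{Don,DSA,CDX}, and for odd $d$ by Chatzikaleas, Donninger and Glogi\'c \cite{CDG}, using the mode stability result of \cite{CoDG}. Glogi\'c \cite{Glo} and Donninger--Ostermann \cite{DO} treated all dimensions and larger spacetime regions, above the critical regularity. Donninger and Wallauch \cite{DW4,DW3} reached the critical Sobolev space for $d=3,4$, so Theorem \ref{radial} is new for $d\geq5$. See also \cite{Wal} for radial Strichartz estimates in similarity variables.

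The closest work is that of Donninger and Moscatelli \cite{DM}. They proved stability without symmetry in $H^k\times H^{k-1}$, with an exponential rate in similarity time, for $k\geq k_0(d)$, where $k_0(d)$ grows like $d^{3/2}$. Their proof rests on the mode stability results \cite{WKD,DM2}. For small data, well-posedness in the critical Besov space is due to Tataru \cite{Tat}, and regularity in the critical Sobolev space to Tao \cite{Tao}.

We use two substantial results from the literature: the high-regularity linear theorem of \cite{DM} (Theorem \ref{DMthm}), and the version of Tataru's estimates due to Candy and Herr \cite{CH} (Theorem \ref{CHthm}). The difficulty in combining them is that a critical perturbation need not decay in similarity time, while the linearization has first-order terms. We choose a frame in which these terms contain only angular derivatives. A wave of frequency $2^k$ and angular frequency $2^i$ then interacts with the background essentially only while $T-t\simeq2^{i-k}$. These interactions are square summable, and this is the summability that the spaces of \cite{CH} require.

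Moving frames are a standard tool for wave maps, see \cite{SS}. Trading tangential for ordinary derivatives is in the spirit of the module regularity of \cite{HMV}. Our treatment of the unstable modes follows \cite{Don,CDG}.

\section{Wave maps in similarity coordinates}

\subsection{Rescaled variables}
We normalize the cone to $\cC:=\cC_{1,0}$ and use the coordinates
\[
\tau=-\log(1-t),\qquad y=\frac x{1-t}.
\]
Functions of $(t,x)$ are identified with functions of $(\tau,y)$. We write $\bu(\tau)$ for the pair $(u,(1-t)\partial_tu)$ as a function of $y\in\B$, and $\tilde\partial u:=(1-t)\nabla_{t,x}u$. Dots denote $\tau$-derivatives.

Let $e:=(0,\dots,0,1)$. Choose $R_\Theta(0)\in SO(d+1)$ smoothly in $\Theta$, with $R_\Theta(0)e=u_\Theta(0)$ and $R_0(0)=1$. Define $R_\Theta(y)\in SO(d+1)$ by taking $u_\Theta(y)$ as its last column and parallel transporting the first $d$ columns along $\rho\mapsto u_\Theta(\rho y)$. This matrix is smooth in $(\Theta,y)$.

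A prime on a vector in $\R^{d+1}$ denotes its first $d$ components. Let $A_j$ be the upper left $d\times d$ block of $R_\Theta^T\partial_{y_j}R_\Theta$. Then $A_j$ is antisymmetric, and parallel transport gives
\begin{equation}\label{gauge}
\sum_jy_jA_j=0.
\end{equation}

\subsection{Perturbations of the blowup solution}
Let $\Theta=\Theta(\tau)$ be a small curve with $\Theta(0)=\dot\Theta(0)=0$. We make the ansatz
\begin{equation}\label{ansatz}
U=R_{\Theta(\tau)}(y)V,\qquad V=V(\phi):=\big(\phi,\sqrt{1-|\phi|^2}\big),
\end{equation}
with $\phi$ small and $\R^d$-valued. Set $g_a:=(R_0^T\partial_{\Theta_a}u_\Theta)'|_{\Theta=0}$ and $\Omega_{jk}:=y_j\partial_{y_k}-y_k\partial_{y_j}$.

\begin{lemma}\label{structure}
The map \eqref{ansatz} solves \eqref{WM} if and only if
\begin{equation}\label{eq}
(\Box+e^{2\tau}K_0)(\phi+\Theta\cdot g)=-\Q(V,V)\phi-e^{2\tau}\cR+e^{2\tau}(K_0-K_\Theta)\phi .
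\end{equation}
Here
\begin{equation}\label{K}
K_\Theta=-2\sum_jA_j\partial_{y_j}+b=\sum_{j,k}a_{jk}\Omega_{jk}+b,
\end{equation}
with matrices $a_{jk},b$ that are smooth in $(\Theta,y)$. The remainder $\cR$ is a finite sum of terms $m(y,\Theta,\phi)\,\alpha_1\alpha_2$, where $m$ is smooth and analytic in $\phi$, $\alpha_1$ is a component of $(\phi,\dot\Theta,\ddot\Theta)$, and $\alpha_2$ is a component of $(\Theta,\dot\Theta,\phi,\tilde\partial\phi)$.
\end{lemma}

\begin{proof}
Put $R=R_{\Theta(\tau)}(y)$ and $W:=e^{-2\tau}R^T\big(2\Q(R,V)+(\Box R)V\big)$. Multiplication of \eqref{WM} by $R^T$ gives
\[
\Box V+\Q(V,V)V+e^{2\tau}\big(W-(W\cdot V)V\big)=0.
\]
The left side is orthogonal to $V$, so only its first $d$ components matter. These manipulations are valid for maps in $H^1_{\rm loc}\cap L^\infty$.

The expression $(W-(W\cdot V)V)'$ has no explicit dependence on $\tau$. It is analytic in $\phi$, quadratic in $\dot\Theta$, and affine in $(\ddot\Theta,\tilde\partial\phi)$. It vanishes when $\Theta$ is constant and $\phi=0$. Let $K_\Theta\phi$ be its linearization in $\phi$ for constant $\Theta$. Subtracting $K_\Theta\phi$ and the part linear in $(\dot\Theta,\ddot\Theta)$ at $(\phi,\Theta)=0$ leaves a remainder $\cR$ of the stated form. The linearization of the whole equation at $(\phi,\Theta)=0$ depends only on the first variation of $U$, which is $R_0(\phi+\Theta\cdot g,0)$. This identifies the left side of \eqref{eq}.

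The first-order part of $K_\Theta\phi$ is $2\sum_j\big(y_jA_j(1-t)\partial_t\phi-A_j\partial_{y_j}\phi\big)$, and the time derivative drops out by \eqref{gauge}. Differentiating \eqref{gauge} gives $(y\cdot\nabla+1)A_j=\sum_ky_k(\partial_kA_j-\partial_jA_k)$. Hence $A_j=\sum_ky_kf_{kj}$ with $f_{kj}(y)=\int_0^1\rho\,(\partial_kA_j-\partial_jA_k)(\rho y)\,d\rho$. Since $f_{kj}=-f_{jk}$, this proves \eqref{K}.
\end{proof}

The operator $K_0$ commutes with the action $u\mapsto Ou(O^{-1}\cdot)$ of $SO(d)$. Its explicit form, which already displays the angular structure for $\Theta=0$, can be found in \cite{DM2}.

Next we describe the initial data. For small $z=(T-1,X)$ let $U^z(t,x):=U(Tt,X+Tx)$. Since $\Theta(0)=\dot\Theta(0)=0$, the data for $\phi$ that correspond to $U^z$ are
\[
\bff_z:=\big(R_0(y)^TU^z\big)'[0].
\]
They depend linearly on $U[0]$. For $U=U_*$ we call them $\bff_z^*$. This is a smooth function of $(z,y)$, and
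\begin{equation}\label{fz}
\bff^*_z=z\cdot\bh+O(|z|^2).
\end{equation}
Here $\bh_0,\dots,\bh_d$ are the data of the linearized solutions $(R_0^T\partial_\mu U_*)'$, which grow like $e^\tau$. The solutions $g_a$ are static and have data $\bg_a=(g_a,y\cdot\nabla g_a)$.

\subsection{Strong light-cone solutions}
Let $P_k$, $k\in\mathbb Z$, be the Littlewood--Paley projections in $x$. An atom is a step function $\sum_J1_J(t)f_J$, where $J$ runs through a finite partition of $[0,\infty)$ into left-closed intervals and $\sum_J\|f_J\|_{L^2}^2\leq1$. Let $\mathsf U^2$ be the space of $\ell^1$-sums of atoms, with the atomic norm. For $u$ on $[0,\infty)\times\R^d$ put
\[
\|u\|_S:=\sum_\pm\big\|e^{\pm it|\nabla|}(u\pm i|\nabla|^{-1}\partial_tu)\big\|_{\mathsf U^2},\qquad c_k(u):=2^{kd/2}\|P_ku\|_S .
\]
Let $F_q$ be the completion, in the norm $\|c_k(u)\|_{\ell^q}$, of the functions $u=\sum_kP_ku$ of finite norm with $P_ku\in C^1_tL^2$ and $\Box P_ku\in L^1_{\rm loc}L^2$. We only use $q\in\{1,2\}$.

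\emph{In all function spaces of Section \ref{proofs} that carry the index $q=2$, only equivariant fields are admitted.} For these fields $P_ku(t,0)=0$, so the sum over low frequencies converges.

We denote by $\Box^{-1}$ the solution operator with zero data at $t=0$. The following is the summed form of \cite[Theorem 2.2]{CH} given in \cite[Section 2.3]{CH}, restricted to $t\geq0$.

\begin{theorem}[Candy--Herr]\label{CHthm}
We have
\[
\|uv\|_{F_1}\lesssim\|u\|_{F_1}\|v\|_{F_1},\qquad
\|\Box^{-1}(w\,\Q(u,v))\|_{F_1}\lesssim\|u\|_{F_1}\|v\|_{F_1}\|w\|_{F_1}.
\]
\end{theorem}

\begin{definition}\label{strong}
A strong solution in $\cC_{T,X}$ is a distributional solution of \eqref{WM} with values in $\Sph^d$ that agrees with an element of $F_1$ near each point of $\cC_{T,X}$.
\end{definition}

Uniqueness and regularity of strong solutions are proved in Lemma \ref{local}.

\section{Proof of the theorems}\label{proofs}

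\subsection{Notation}
Implicit constants depend only on $d$ and on the number of derivatives involved, and $N$ denotes a large fixed integer. We set
\[
s:=\tfrac{d-1}2,\qquad p:=\tfrac{2d}{d-1},\qquad\cH^\sigma:=H^\sigma(\B)\times H^{\sigma-1}(\B),\qquad\cH:=\cH^{s+1}.
\]
Spaces on balls carry quotient norms. We fix a universal extension operator $\cE$ from $\B$ to functions supported in $\B_2$. By averaging, we may assume that it commutes with rotations.

We have $B^{d/2}_{2,1}\subset B^s_{p,1}$. Since $0<\frac d2-1<s=\frac dp$, Bony's decomposition \cite{BCD} gives
\begin{equation}\label{product}
\|uv\|_{B^{d/2-1}_{2,q}}\lesssim\|u\|_{B^s_{p,1}}\|v\|_{B^{d/2-1}_{2,q}},\qquad 1\leq q\leq\infty.
\end{equation}

For $n\geq0$ let $I_n$ be the time interval on which $2^{-n-1}<1-t\leq2^{-n}$. Norms on $I_n\times\B$ are always taken in the variables $(\tau,y)$. Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$, and put $\chi_k(t):=\chi(2^k(1-t))$. On $I_n$ we have $\chi_k=1$ for $k>n$ and $\chi_k=0$ for $k<n$.

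\subsection{Functional setting}
The action of $SO(d)$ on vector fields is unitary on each $H^\sigma$. Its generators $\cJ_{jk}$ differ from $\Omega_{jk}$ by constant matrices. For $i\geq0$ let $E_i$ be the spectral projection of $1-\sum_{j<k}\cJ_{jk}^2$ onto $[4^i,4^{i+1})$. These projections are mutually orthogonal. They commute with $\Box$, $K_0$, $P_k$, $\cE$, dilations and radial cutoffs.

On the range of $E_i$ we have $\|u\|_{H^\sigma}+\sum\|\cJ_{jk}u\|_{H^\sigma}\simeq2^i\|u\|_{H^\sigma}$. On a bounded domain, $\cJ_{jk}$ costs at most one derivative. Therefore
\begin{equation}\label{angular}
2^i\|E_iu\|_{H^\sigma(\B)}\lesssim\|E_iu\|_{H^{\sigma+1}(\B)},\qquad\sigma\geq0.
\end{equation}
The same holds on $\R^d$ for functions supported in a fixed ball.

\begin{lemma}\label{S}
The norm $S$ has the following properties.
\begin{enumerate}
\item $\|u\|_S\lesssim\|u(0)\|_{L^2}+\||\nabla|^{-1}\partial_tu(0)\|_{L^2}+\||\nabla|^{-1}\Box u\|_{L^1L^2}$.
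\item $\sum_i\|E_iu\|^2_{L^\infty L^2}+\||\nabla|^{-1}\partial_tu\|^2_{L^\infty L^2}\lesssim\|u\|_S^2$. Moreover, Strichartz estimates for free waves with time exponent at least $2$ hold with $\|u\|_S$ on the right.
\item If $u_n$ is supported in $I_{n-1}\cup I_n$, then $\|\sum_nu_n\|_S^2\lesssim\sum_n\|u_n\|_S^2$.
\item $\|\chi_kP_ku\|_S\lesssim\|P_ku\|_S$ for $k\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is checked on atoms. For example, $\sum_i\sup_J\|E_if_J\|^2\leq\sum_J\|f_J\|^2$.

For (3) it suffices to consider finitely many $w_n\in\mathsf U^2$ supported in disjoint intervals $J_n$. Write $w_n=\Lambda_n\sum_jp_{n,j}1_{J_n}\alpha_{n,j}$ with atoms $\alpha_{n,j}$, probability vectors $(p_{n,j})_j$, and $\Lambda_n\leq2\|w_n\|_{\mathsf U^2}$. Then $\sum_nw_n$ is a convex combination of the functions $\sum_n\Lambda_n1_{J_n}\alpha_{n,j_n}$. Each of these is $(\sum\Lambda_n^2)^{1/2}$ times an atom.

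A continuous operator-valued function $m(t)$ of variation $O(1)$ can be written as $m(0)+\sum_{l\geq0}m_l$, where $m_l$ is a step function with $O(2^l)$ steps of norm $O(2^{-l})$. By the preceding argument, multiplication by $m_l$ has norm $O(2^{-l/2})$ on $\mathsf U^2$. So multiplication by $m$ is bounded. For (4), apply this at frequency $2^k$ to $\chi_k$, $|\nabla|^{-1}\chi_k'$ and $|\nabla|^{-1}\chi_k'e^{\pm2it|\nabla|}$. The same step function expansion gives $\|w\|_{\mathsf U^2}\lesssim\|w(0)\|_{L^2}+\|\partial_tw\|_{L^1L^2}$, which is (1).
\end{proof}

Perturbations will lie in the spaces $\cX_2:=F_2$ and
\[
\cX_1:\qquad\|\phi\|_{\cX_1}:=\|\phi\|_{F_1}+\int_0^\infty\|\phi(\tau)\|_{L^2(\B)}\,d\tau .
\]
Modulation curves lie in the space $\cM$ of $\Theta$ with $\Theta(0)=\dot\Theta(0)=0$ and norm $\|\dot\Theta\|_{L^1}+\|\ddot\Theta\|_{L^1}$. This norm controls $\Theta$ and $\dot\Theta$ uniformly. As $\tau\to\infty$, we have $\dot\Theta\to0$ and $\Theta$ has a limit $\Theta(\infty)$.

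Forcing terms $H$ on $[0,\infty)\times\R^d$ are measured by
\[
\|H\|_{N_q}:=\|\Box^{-1}H\|_{F_q}+\|b_k(H)\|_{\ell^q},\qquad b_k(H):=2^{k(\frac d2-1)}\sup_{t\geq0}\|P_kH\|_{L^1([t,t+2^{-k}];L^2)} .
\]
Lemma \ref{S}(1) gives
\begin{equation}\label{L1L2}
\|H\|_{N_q}\lesssim\big\|2^{k(\frac d2-1)}\|P_kH\|_{L^1L^2}\big\|_{\ell^q}.
\end{equation}

Finally, for sequences indexed by $n,i\geq0$, and extended by zero, let
\[
\|a\|_{\mathfrak s_q}:=\Big\|\Big(\sum_{n+i=j}|a_{n,i}|^2\Big)^{1/2}\Big\|_{\ell^q_j}.
\]
Shifts in $(n,i)$ do not increase this norm, so convolution with a summable kernel is bounded. For functions on $\cC$ we define
\[
\|G\|_{Z_q^\pm}:=\big\|2^{\pm i/2}\|E_iG\|_{L^1(I_n;H^s(\B))}\big\|_{\mathfrak s_q},\qquad
\|\bw\|_{Y_q}:=\big\|2^{-i/2}\|E_i\bw\|_{L^\infty(I_n;\cH)}\big\|_{\mathfrak s_q}.
\]
Summing a geometric series in $i$, we see that
\begin{equation}\label{smoothZ}
\|G\|_{Z_q^-}\lesssim\big\|\|G\|_{L^1(I_n;H^s(\B))}\big\|_{\ell^q_n}.
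\end{equation}
By \eqref{angular} and $s\geq1$, the series $\sum_iE_i\bw$ and $\sum_iE_iG$ converge in $L^\infty_{\rm loc}\cH^1$ and $L^1_{\rm loc}L^2$, respectively.

\subsection{Restriction to the cone and extension from it}

\begin{lemma}\label{restrict}
Let $\phi\in\cX_q$. Then
\begin{enumerate}
\item $\|\phi\|_{Z_q^+}\lesssim\|\phi\|_{\cX_q}$;
\item $\|\bphi(\tau)\|_{\cB_q(\B)}\lesssim\|\phi\|_{\cX_q}$, and the left side tends to $0$ as $\tau\to\infty$;
\item if $q=1$, then $\int_0^\infty\|\phi(\tau)\|_{B^s_{p,1}(\B)}\,d\tau\lesssim\|\phi\|_{\cX_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_k=c_k(\phi)$ and $\tilde c_n:=\sum_k2^{-|k-n|}c_k$. On $I_n$ we split $\phi=P_{<n}\phi+P_{\geq n}\phi$.

Bernstein's inequality gives $\|\tilde\partial P_{<n}\phi\|_{C^N}\lesssim\tilde c_n$. Also $\|P_{\geq n}\phi\|_{L^2(\B)}\lesssim\tilde c_n$. Hence
\begin{equation}\label{low}
\|P_{<n}\phi(\tau)\|_{C^N(\overline\B)}\lesssim\tilde c_n+\|\phi(\tau)\|_{L^2(\B)} .
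\end{equation}
For $q=2$ the last term can be omitted, because $P_{<n}\phi$ vanishes at $y=0$. For $q=1$ it is bounded and integrable. It also tends to $0$, because $\phi$ is continuous at $(t,x)=(1,0)$. Together with \eqref{angular}, this proves all three claims for the low frequencies.

Now let $k=n+m$ with $m\geq0$, and put $c_{k,i}:=2^{kd/2}\|E_iP_k\phi\|_{L^\infty L^2}$. Then $\sum_ic_{k,i}^2\lesssim c_k^2$ by Lemma \ref{S}(2). On $I_n$ the function $E_iP_k\phi$ has frequency $2^m$ in $y$. Its $H^s(\B)$ norm is $O(2^{-m/2}c_{k,i})$, and by \eqref{angular} it is also $O(2^{m/2-i}c_{k,i})$. Therefore
\[
2^{i/2}\|E_iP_{\geq n}\phi\|_{L^\infty(I_n;H^s(\B))}\lesssim\sum_{l\in\mathbb Z}2^{-|l|/2}c_{n+i+l,i}.
\]
For fixed $l$, the sequence $c_{n+i+l,i}$ has $\mathfrak s_q$ norm $O(\|c_k\|_{\ell^q})$. This proves (1).

The contribution of $P_{\geq n}\phi$ to (2) is bounded by $\|(c_k)_{k\geq n}\|_{\ell^q}$.

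For (3), the pair $(6,p)$ is wave admissible since $\frac16\leq\frac{d-1}{4d}$. Thus $\|P_k\phi\|_{L^6L^p}\lesssim2^{-k(s+1/6)}c_k$. After rescaling this becomes $\|P_k\phi\|_{L^6(I_n;B^s_{p,1}(\B))}\lesssim2^{(n-k)/6}c_k$, which is summable over $0\leq n\leq k$.
\end{proof}

\begin{lemma}\label{magnetic}
Let $a(\tau,y)$ be a matrix with $\|a(\tau)\|_{C^N(\overline\B)}\leq1$. Then
\[
\|a\Omega_{jk}\phi\|_{Z_q^-}+\|a\phi\|_{Z_q^-}\lesssim\|\phi\|_{Z_q^+}.
\]
\end{lemma}

\begin{proof}
Both $a$ and $[\cJ_{jk},a]$ are bounded on $H^s(\B)$, so $2^i\|E_iaE_{i'}\|\lesssim2^{i'}$. The same argument applies to the adjoint of $a$, because $\cJ_{jk}$ is skew-adjoint. Hence $\|E_iaE_{i'}\|\lesssim2^{-|i-i'|}$, and
\[
2^{-i/2}\big(\|E_ia\cJ_{jk}\phi\|_{H^s}+\|E_ia\phi\|_{H^s}\big)\lesssim\sum_{i'}2^{-|i-i'|/2}\,2^{i'/2}\|E_{i'}\phi\|_{H^s}.
\]
It remains to integrate over $I_n$ and take the $\mathfrak s_q$ norm.
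\end{proof}

\begin{lemma}\label{extend}
Let $w$ be a function on $\cC$ with $\bw\in Y_q$ and $G:=e^{-2\tau}\Box w\in Z_q^-$. Then $w$ has an extension in $\cX_q$, linear in $w$, of norm $O(\|\bw\|_{Y_q}+\|G\|_{Z_q^-})$.
\end{lemma}

\begin{proof}
Let $a_{n,i}$ be the sum of the entries with indices $(n-1,i)$ and $(n,i)$ in the sequences that define the two norms. Set $\eta_0:=\chi_0$ and $\eta_n:=\chi_n-\chi_{n-1}$. This is a partition of unity on $[0,1)$ subordinate to the intervals $I_{n-1}\cup I_n$.

On $I_{n-1}\cup I_n$, solve the inhomogeneous wave equation on $\R^d$ with initial data $\cE E_i\bw$ and forcing $e^{2\tau}\cE E_iG$. By finite speed of propagation, the solution equals $E_iw$ in the cone. Multiply it by $\eta_n(t)\zeta(2^nx)$, where $\zeta$ is a radial cutoff equal to $1$ on $\B_2$. Call the result $w_{n,i}$.

Rescale spacetime by $2^n$ about $(1,0)$. Then $w_{n,i}$ is supported in a fixed ball and lies in the range of $E_i$. The energy inequality gives $\|\Box w_{n,i}\|_{L^1H^s}\lesssim2^{i/2}a_{n,i}$, and then \eqref{angular} gives $\|\Box w_{n,i}\|_{L^1H^{s-1}}\lesssim2^{-i/2}a_{n,i}$. The data at $t=0$ vanish for $n\geq1$ and obey the corresponding bounds for $n=0$. We use the first bound at frequencies above $2^i$ and the second at frequencies below. Lemma \ref{S}(1) then yields, in the original variables,
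\[
c_k(w_{n,i})\lesssim2^{-|k-n-i|/2}a_{n,i}.
\]
For each fixed value $l$ of $n+i-k$, we sum over $n$ by Lemma \ref{S}(3). This gives
\[
c_k\Big(\sum_{n,i}w_{n,i}\Big)\lesssim\sum_l2^{-|l|/2}\Big(\sum_{n+i=k+l}a_{n,i}^2\Big)^{1/2}.
\]
So the series converges in $F_q$, with norm $O(\|a\|_{\mathfrak s_q})$, and its sum extends $w$. For $q=1$, \eqref{angular} also gives $\int_0^\infty\|w\|_{L^2(\B)}d\tau\lesssim\sum_{n,i}2^{-i/2}a_{n,i}\lesssim\|a\|_{\mathfrak s_1}$.
\end{proof}

\subsection{The linearized semigroup}
Let $\bS(\tau)\bff:=\bu(\tau)$, where $(\Box+e^{2\tau}K_0)u=0$ in $\cC$ and $\bu(0)=\bff$. By standard linear theory, $\bS$ is a strongly continuous semigroup on $\cH^\sigma$ for every $\sigma\geq1$, and it commutes with rotations. A right-hand side $e^{2\tau}G$ contributes the Duhamel term $\int_0^\tau\bS(\tau-\tau')(0,G(\tau'))\,d\tau'$.

We quote the linear stability result of \cite[Section 2]{DM}. It is formulated there in the stereographic chart, where the perturbation differs from ours by a smooth positive factor depending only on $y$.

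\begin{theorem}[Donninger--Moscatelli]\label{DMthm}
For sufficiently large integers $m$ there are $\epsilon>0$ and bounded projections $\Pi_0,\Pi_1$ on $\cH^m$, commuting with $\bS$, whose ranges are spanned by the $\bg_a$ and by the $\bh_\mu$, respectively, such that
\begin{equation}\label{decay}
\|\bS(\tau)-e^\tau\Pi_1-\Pi_0\|\lesssim e^{-\epsilon\tau},\qquad\tau\geq0.
\end{equation}
\end{theorem}

\begin{prop}\label{semigroup}
The projections $\Pi_0,\Pi_1$ extend boundedly to $\cH$, and \eqref{decay} holds on $\cH$ for some $\epsilon>0$.
\end{prop}

\begin{proof}
Let $D_j:=\partial_{x_j}+e^\tau A_j(y)$ with $\Theta=0$. By \eqref{K}, the equation reads $\partial_t^2u-\sum_jD_jD_ju=e^{2\tau}\tilde b(y)u$ with a smooth matrix $\tilde b$.

Let $m\geq2$ be an integer and let $w=D^\alpha u$ with $|\alpha|=m-1$. The commutator of $\partial_t^2-\sum_jD_jD_j$ with any $D_k$ is of first order. Hence $\partial_t^2w-\sum_jD_jD_jw$ contains at most $m-1$ derivatives of $u$, and at most one of them is a time derivative. Since the $A_j$ are antisymmetric and the flux through the cone has a sign,
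\[
\frac d{dt}\,\frac12\int_{\B_{1-t}}\big(|\partial_tw|^2+|Dw|^2\big)\leq\int_{\B_{1-t}}\Big(\partial_tw\cdot\big(\partial_t^2w-\sum_jD_jD_jw\big)+\sum_jD_jw\cdot[\partial_t,D_j]w\Big).
\]
The right side is bounded by the square root of the energy times a lower-order norm of $u$. Integrating and passing to the variable $y$, we obtain
\[
\|\bS(\tau)\bff\|_{\cH^m}\leq Ce^{(\frac d2-m)\tau}\|\bff\|_{\cH^m}+C_\tau\|\bff\|_{\cH^{m-1}},
\]
with $C$ independent of $\tau$.

Let $J_l\bff:=(P_{\leq l}\cE\bff)|_\B$. This operator is compact on each $\cH^\sigma$, and the last estimate gives
\[
\limsup_{l\to\infty}\|\bS(\tau)(1-J_l)\|_{\cH^m\to\cH^m}\lesssim e^{(\frac d2-m)\tau}.
\]
Take $m=\frac{d+1}2$ if $d$ is odd, and interpolate between $m=\frac d2$ and $m=\frac d2+1$ if $d$ is even. It follows that the distance from $\bS(\tau)$ to the compact operators on $\cH$ is $O(e^{-\tau/2})$. So for some $\tau_0$ the essential spectral radius of $\bS(\tau_0)$ is less than $1$.

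Let $\Pi$ be the Riesz projection of $\bS(\tau_0)$ for the spectrum outside the open unit disk. It has finite rank, and $\bS$ decays exponentially on $\ker\Pi$. No nonzero element of $\rg\Pi$ has an orbit tending to $0$. For smooth $\bff$, Theorem \ref{DMthm} therefore gives $\Pi\bff=\Pi_0\bff+\Pi_1\bff$. By density, $\rg\Pi$ is spanned by the $\bg_a$ and $\bh_\mu$, and the claim follows.
\end{proof}

The projections $\Pi_0,\Pi_1$ commute with rotations and have finite rank. Hence there is an $i_0$ such that $\Pi_0E_i=\Pi_1E_i=0$ for $i>i_0$. For $d\geq3$ the space $\mathfrak{so}(d+1)\times\R^d$ has no nonzero $SO(d)$-invariant vector. So on equivariant fields $\Pi_0=0$, and $\Pi_1$ has range $\langle\bh_0\rangle$.

\subsection{Time evolution at critical regularity}

\begin{prop}\label{linear}
Let $q\in\{1,2\}$. There is a bounded linear map
\[
\cB_q(\B)\times N_q\times Z_q^-\ni(\bff,H,G)\longmapsto(\phi,\Theta,\bc)\in\cX_q\times\cM\times\rg\Pi_1
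\]
such that $\Theta$ is smooth and
\[
(\Box+e^{2\tau}K_0)(\phi+\Theta\cdot g)=H+e^{2\tau}G\quad\text{in }\cC,\qquad\bphi(0)=\bff-\bc .
\]
If $q=2$, then $\Theta=0$ and $\bc\in\langle\bh_0\rangle$. The projections $\Pi_0,\Pi_1$ extend boundedly to $\cB_q(\B)$. If $H=G=0$, then $\bc=\Pi_1\bff$ and $\Theta(\infty)\cdot\bg=\Pi_0\bff$.
\end{prop}

\begin{proof}
Assume that $(\bff,H,G)$ has norm at most $1$.

\emph{Step 1: The rough part.} Let $v^0\in F_q$ solve $\Box v^0=H$ with data $\cE\bff$, and set
\[
v:=\sum_{k\geq0}\chi_kP_kv^0 .
\]
By Lemma \ref{S}(4), $\|v\|_{F_q}\lesssim1$. On $I_n$ only the terms with $k\geq n$ occur, so $\|v\|_{L^2(\B)}\lesssim\sum_{k\geq n}2^{(n-k)d/2}c_k(v^0)$. Thus $\|v\|_{\cX_q}\lesssim1$. Lemmas \ref{restrict} and \ref{magnetic} give $\|K_0v\|_{Z_q^-}\lesssim1$.

On $I_n$ we have
\[
H-\Box v=P_{<n}H+(1-\chi_n)P_nH-2\chi_n'\partial_tP_nv^0-\chi_n''P_nv^0 .
\]
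By Bernstein's inequality,
\[
\|e^{-2\tau}(H-\Box v)\|_{L^1(I_n;C^N)}\lesssim c_n(v^0)+\sum_{k\leq n}2^{k-n}b_k(H).
\]
In view of \eqref{smoothZ}, the function
\[
\tilde G:=G+e^{-2\tau}(H-\Box v)-K_0v
\]
is therefore bounded in $Z_q^-$. Moreover, $\bw_0:=\bff-\mathbf v(0)=(P_{<0}\cE\bff)|_\B$ is bounded in $\cH$.

\emph{Step 2: The correction.} Put $\mathbf G:=(0,\tilde G)$ and $\Pi_{\rm s}:=1-\Pi_0-\Pi_1$. Define
\begin{gather*}
a(\tau)\cdot\bg:=\Pi_0\bw_0+\int_0^\tau\Pi_0\mathbf G(\tau')\,d\tau',\qquad
\bc:=\Pi_1\bw_0+\int_0^\infty e^{-\tau'}\Pi_1\mathbf G(\tau')\,d\tau',\\
\bw_1(\tau):=\bS(\tau)\Pi_{\rm s}\bw_0+\int_0^\tau\bS(\tau-\tau')\Pi_{\rm s}\mathbf G(\tau')\,d\tau'-\int_\tau^\infty e^{\tau-\tau'}\Pi_1\mathbf G(\tau')\,d\tau' .
\end{gather*}
These formulas are applied to each $E_i$ component separately. Then $\bw:=\bw_1+a\cdot\bg$ is the pair associated with a solution of
\[
(\Box+e^{2\tau}K_0)w=e^{2\tau}\tilde G,\qquad\bw(0)=\bw_0-\bc.
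\]
By Proposition \ref{semigroup}, with a possibly smaller $\epsilon>0$,
\[
\|E_i\bw_1\|_{L^\infty(I_n;\cH)}\lesssim2^{-\epsilon n}+\sum_{n'}2^{-\epsilon|n-n'|}\|E_i\tilde G\|_{L^1(I_{n'};H^s)} .
\]
Hence $\|\bw_1\|_{Y_q}\lesssim1$. Only the components $i\leq i_0$ contribute to $\bc$ and $a$. It follows that $\|\bc\|\lesssim1$, that $|a(0)|+\|\dot a\|_{L^1}\lesssim1$ if $q=1$, and that $a=0$ if $q=2$.

\emph{Step 3: Modulation.} Fix $\kappa\in C_c^\infty(0,1)$ with $\int\kappa=1$. Extend $a$ by zero to $\tau<0$ and set $\Theta:=\kappa*a$. Then $\Theta$ is smooth and $\|\Theta\|_\cM\lesssim1$. Also, the suprema of $|a-\Theta|+|\dot\Theta|$ over the intervals $I_n$ have a bounded sum.

The function $w^\flat:=w-\Theta\cdot g$ satisfies
\begin{align*}
\bw^\flat&=\bw_1+(a-\Theta)\cdot\bg-(0,\dot\Theta\cdot g),\\
e^{-2\tau}\Box w^\flat&=\tilde G-K_0w^\flat-\ddot\Theta\cdot g-\dot\Theta\cdot(g+2y\cdot\nabla g).
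\end{align*}
The first expression is bounded in $Y_q$. The second is then bounded in $Z_q^-$, because $K_0:H^{s+1}\to H^s$ commutes with $E_i$. We extend $w^\flat$ by Lemma \ref{extend} and set $\phi:=v+w^\flat$. This function solves the stated problem.

\emph{Step 4: The projections.} Let $H=G=0$ and $\bff\in\cH$. By uniqueness in the energy space, the pair associated with $\phi+\Theta\cdot g$ is
\[
\bS(\tau)(\bff-\bc)=e^\tau(\Pi_1\bff-\bc)+\Pi_0\bff+o(1).
\]
By Lemma \ref{restrict}(2), this pair converges to $\Theta(\infty)\cdot\bg$. This identifies $\bc$ and $\Theta(\infty)$. Both are bounded functions of $\bff\in\cB_q(\B)$, and $\cH$ is dense, so the last assertions follow.
\end{proof}

\subsection{Estimates for the nonlinearity}
In $\cC$, the right side of \eqref{eq} equals $H+e^{2\tau}G$, where
\[
H(\phi,\Theta):=-\Q(V,V)\phi-1_{t<1}e^{2\tau}\cE\cR,\qquad G(\phi,\Theta):=(K_0-K_\Theta)\phi .
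\]

\begin{lemma}\label{nonlin}
For small $\eta>0$, the map $(\phi,\Theta)\mapsto(H,G)$ from the ball of radius $\eta$ in $\cX_1\times\cM$ to $N_1\times Z_1^-$ vanishes at $0$ and has Lipschitz constant $O(\eta)$.
\end{lemma}

\begin{proof}
For $G$ this follows from \eqref{K} and Lemmas \ref{restrict}(1) and \ref{magnetic}.

Since $F_1$ is an algebra, $V-e\in F_1$ is an analytic function of $\phi$ that vanishes at $0$. So for the first term of $H$ it suffices to show
\[
\|w\,\Q(u,v)\|_{N_1}\lesssim\|u\|_{F_1}\|v\|_{F_1}\|w\|_{F_1}.
\]
Theorem \ref{CHthm} bounds the first part of the norm. For the second part, note that $b_k(H)\leq2^{k(\frac d2-2)}\|P_kH\|_{L^\infty L^2}$. We apply twice the product law
\[
\dot B^{\sigma_1}_{2,1}\cdot\dot B^{\sigma_2}_{2,1}\subset\dot B^{\sigma_1+\sigma_2-d/2}_{2,1},\qquad\sigma_1,\sigma_2\leq\tfrac d2,\quad\sigma_1+\sigma_2>0,
\]
in the Chemin--Lerner form, with the supremum in time inside the dyadic sum \cite[Chapter 2]{BCD}. In both applications $\sigma_1+\sigma_2=d-2>0$.

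By \eqref{L1L2} and scaling, the second term of $H$ is controlled by $\int_0^\infty\|\cR\|_{B^{d/2-1}_{2,1}(\B)}d\tau$. Consider a term $m\alpha_1\alpha_2$ of $\cR$. By Lemma \ref{restrict}, the factors $\alpha_1$ and $\alpha_2$ are bounded linear functions of $(\phi,\Theta)$ with values in $L^1_\tau B^s_{p,1}$ and $L^\infty_\tau B^{d/2-1}_{2,1}$, respectively. The factor $m$ is bounded and Lipschitz with values in $L^\infty_\tau B^{d/2}_{2,1}$, because $B^{d/2}_{2,1}(\B)$ is an algebra. Now use \eqref{product} twice.
\end{proof}

We turn to the co-rotational equation. Since $\partial_\psi U=R_0(\frac xr,0)$ at $U=U_*$, its linearization at $\Psi_*$ is the restriction of $\Box+e^{2\tau}K_0$ to equivariant fields. So $\phi:=\Psi-\Psi_*$ has to solve
\begin{equation}\label{eqrad}
(\Box+e^{2\tau}K_0)\phi=\cN(\Psi_*+\phi)-\cN(\Psi_*)-D\cN(\Psi_*)\phi .
\end{equation}

\begin{lemma}\label{nonlinrad}
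For $\phi$ in a small ball of radius $\eta$ in $F_2$, the right side of \eqref{eqrad} can be written in $\cC$ as $H+e^{2\tau}G$, where $\phi\mapsto(H,G)\in N_2\times Z_2^-$ vanishes at $0$ and has Lipschitz constant $O(\eta)$. Moreover,
\begin{equation}\label{weighted}
\|r^{-1/2}\phi\|_{L^2L^\infty}\lesssim\|\phi\|_{F_2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi_k:=P_k\phi$ and $c_k=c_k(\phi)$. We have
\begin{equation}\label{L2Linf}
\|\phi_k\|_{L^2L^\infty}\lesssim2^{-k/2}c_k .
\end{equation}
For $d\geq4$ this follows from the endpoint Strichartz estimate \cite{KT} and Bernstein's inequality. For $d=3$ it follows from the radial endpoint estimate \cite{KM}, because equivariant fields are gradients of radial functions and atoms can be averaged over $SO(d)$.

Since $\phi_k(t,0)=0$, we have $|\phi_k|\lesssim\min(1,2^kr)\|\phi_k\|_{L^\infty_x}$. Hence $r^{-1/2}|\phi|\lesssim\sup_k2^{k/2}\|\phi_k\|_{L^\infty_x}$, which gives \eqref{weighted}. The radial Sobolev inequality $r^{d-1}|\phi_k|^2\lesssim\|\phi_k\|_{L^2}\|\nabla\phi_k\|_{L^2}$ gives
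\[
|\phi_k|\lesssim c_k\min\big(2^kr,(2^kr)^{-s}\big).
\]
Thus $\sum_k|\phi_k|\lesssim\|\phi\|_{F_2}$ pointwise.

Write an equivariant field as $\Psi=xu$. Then
\begin{equation}\label{div}
u(x)=\int_0^1(\operatorname{div}\Psi)(\theta x)\,\theta^{d-1}d\theta .
\end{equation}
There are entire functions $\Gamma_0,\Gamma_1$ such that $\cN(\Psi)=u^2\Gamma_0(\Psi\cdot\Psi)\Psi$ and $D\cN(\Psi)\phi=u^2\Gamma_1(\Psi\cdot\Psi)\phi$ for equivariant $\phi$.

Now let $\phi$ be complex-valued with $\|\phi\|_{F_2}<1$. Let $\zeta$ be a radial cutoff equal to $1$ on $\B$. For $k,n\geq0$ define
\begin{align*}
H_k&:=1_{I_0\cup\dots\cup I_k}\,\zeta(y)\big[\cN(\Psi_*+P_{\leq k}\phi)-\cN(\Psi_*+P_{<k}\phi)\big],\\
G^0|_{I_n}&:=e^{-2\tau}\big[\cN(\Psi_*+P_{<n}\phi)-\cN(\Psi_*)\big].
\end{align*}
By telescoping, $\cN(\Psi_*+\phi)-\cN(\Psi_*)=\sum_kH_k+e^{2\tau}G^0$ in $\cC$. By \eqref{low} and \eqref{div}, $\|G^0\|_{C^N(\overline\B)}\lesssim\tilde c_n$ on $I_n$. So $G^0$ is bounded in $Z_2^-$.

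The bracket in $H_k$ is the average over $\theta\in[0,1]$ of $u^2\Gamma_1(\Psi\cdot\Psi)\phi_k$, where $\Psi=\Psi_*+P_{<k}\phi+\theta\phi_k$. On the support of $H_k$ we have $1-t\gtrsim2^{-k}$. By \eqref{L2Linf}, \eqref{div} and the explicit form of $\Psi_*$, for all $m\geq0$ we have there
\[
|\nabla_x^m\Psi|\lesssim2^{km},\qquad\|\nabla_x^mu\|_{L^2L^\infty}\lesssim2^{k(m+1/2)} .
\]
Placing $\phi_k$ in $L^\infty L^2$, we get $\|\nabla_x^mH_k\|_{L^1L^2}\lesssim2^{k(m+1-d/2)}c_k$. Using $m=0$ for $j\leq k$ and $m=d$ for $j>k$, we find
\[
2^{j(\frac d2-1)}\|P_jH_k\|_{L^1L^2}\lesssim2^{-|j-k|/2}c_k .
\]
By \eqref{L1L2}, $\sum_kH_k$ converges and is bounded in $N_2$.

Thus $\mathcal T(\phi):=(\sum_kH_k,G^0)$ is a bounded map on the complex unit ball with $\mathcal T(0)=0$. It is holomorphic, being a bounded pointwise limit of holomorphic partial sums. We set $(H,G):=\mathcal T(\phi)-D\mathcal T(0)\phi$. Cauchy's estimates give the Lipschitz bound.
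\end{proof}

\subsection{The abstract nonlinear Cauchy problem}

\begin{prop}\label{fixed}
Let $q\in\{1,2\}$. For all sufficiently small $\bff\in\cB_q(\B)$ there is a triple $(\phi,\Theta,\bc)\in\cX_q\times\cM\times\rg\Pi_1$, Lipschitz in $\bff$ and of norm $O(\|\bff\|)$, with $\bphi(0)=\bff-\bc$ and $\Theta$ smooth. It solves \eqref{eq} in $\cC$ if $q=1$, and \eqref{eqrad} if $q=2$. Furthermore,
\begin{equation}\label{expansion}
\bc=\Pi_1\bff+O(\|\bff\|^2),\qquad\Theta(\infty)\cdot\bg=\Pi_0\bff+O(\|\bff\|^2).
\end{equation}
\end{prop}

\begin{proof}
Compose the map from Lemma \ref{nonlin} or Lemma \ref{nonlinrad} with the linear map from Proposition \ref{linear}. The result is a contraction on a small ball in $\cX_q\times\cM$, and it depends affinely on $\bff$. At the fixed point, $(\phi,\Theta)=O(\|\bff\|)$ and $(H,G)=O(\|\bff\|^2)$. This gives \eqref{expansion}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
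Translations and dilations act continuously on $\cB_1$. So $z\mapsto\bff_z\in\cB_1(\B)$ is continuous, and $\bff_z=z\cdot\bh+O(\delta+|z|^2)$ by \eqref{fz}. Identify $\rg\Pi_1$ with $\R^{1+d}$ by means of the basis $\bh$. Then \eqref{expansion} gives
\[
|z-\bc(\bff_z)|\lesssim\delta+|z|^2 .
\]
By Brouwer's theorem, $\bc(\bff_z)=0$ for some $|z|\lesssim\delta$.

For this $z$, the map \eqref{ansatz} is a strong solution in $\cC$ with data $U^z[0]$. By Lemma \ref{restrict}(2), \eqref{product} and the algebra property of $B^{d/2}_{2,1}$, its distance from $U_{\Theta(\infty)}[0]$ in $\cB_1(\B)$ is $O(\delta)$ and tends to $0$. Undoing the translation and dilation gives (2) and the existence part of (1). The rest of (1) is Lemma \ref{local}.

For (3), choose $\delta_0$ small compared with $\epsilon_0$ and suppose that $\varrho:=|(T,X)-(T',X')|>0$. The two solutions agree on the intersection of the cones. Consider the time at which $T-t=4\varrho$, and put $(\sigma,\xi):=(T'-T,X'-X)/(4\varrho)$. Comparing the two approximations of $U(t)$ gives
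\[
\Big\|u_*-u_*\Big(\frac{\cdot-\xi}{1+\sigma}\Big)\Big\|_{L^2(\B_{1/4})}\lesssim\epsilon_0 .
\]
Since $u_*$ is injective, the left side has a positive minimum on the compact set $|(\sigma,\xi)|=\frac14$. This is a contradiction for small $\epsilon_0$. \qed

\subsection{Proof of Theorem \ref{sharp}}
Let $\bff_n=(\bff_{a,n})_a$ be the sequences from Proposition \ref{modes}. For $|(z,\theta)|\leq2c$, apply Proposition \ref{fixed} to
\[
\bff=\bff_z^*+\theta\cdot\bff_n .
\]
By \eqref{fz} and \eqref{expansion}, the continuous map $(z,\theta)\mapsto(\bc,\Theta(\infty))$ differs from the identity by $O(c^2)+o(1)$ as $n\to\infty$. If $c$ is small and $n$ is large, Brouwer's theorem shows that it takes the prescribed value $(0,\Theta)$ at some point $(z_n,\theta_n)$.

Define smooth data $U_n^{z_n}[0]$ on $\B_3$ as the data of $R_0V(\phi)$, where $\phi[0]=\bff^*_{z_n}+\theta_n\cdot\bff_n$. Undoing the translation and dilation gives $U_n[0]$ on $\B_2$. These data are $O(c)$-close to $U_*[0]$ in $\cB_1$, and their solution converges to the profile $u_\Theta$. By Theorem \ref{main}(3), this is the profile in Theorem \ref{main}.

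It remains to compare $U_n^{z_n}[0]$ with $U_*^{z_n}[0]$, which corresponds to $\phi[0]=\bff^*_{z_n}$. Write $\bff^*_{z_n}=(f_1^*,f_2^*)$ and $\theta_n\cdot\bff_n=(f_1,f_2)$. Since $f_1^*$ is smooth and $f_1$ is small in $L^\infty$, Moser's inequality bounds
\[
V(f_1^*+f_1)-V(f_1^*)\qquad\text{and}\qquad\big(DV(f_1^*+f_1)-DV(f_1^*)\big)f_2^*
\]
in $B^{d/2}_{2,q}$ by $\|f_1\|_{B^{d/2}_{2,q}}$. The remaining term $DV(f_1^*+f_1)f_2$ is bounded in $B^{d/2-1}_{2,q}$ by $\|f_2\|_{B^{d/2-1}_{2,q}}$, thanks to \eqref{product}. These norms tend to $0$ for every $q>1$. \qed

\subsection{Proof of Theorem \ref{radial}}
The data
\[
\bff_T:=\big(\Psi(0,T\cdot),T\partial_t\Psi(0,T\cdot)\big)-\Psi_*[0]
\]
depend continuously on $T$ in $\cB_2(\B)$ and equal $(T-1)\bh_0+O(\delta+|T-1|^2)$. By \eqref{expansion} and the intermediate value theorem, $\bc(\bff_T)=0$ for some $|T-1|\lesssim\delta$. Claims (1) and (2) now follow from Proposition \ref{fixed}, Lemma \ref{restrict}(2) and \eqref{weighted}.

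The difference $w$ of two solutions in the uniqueness class satisfies $|\Box w|\leq\gamma(t)|w|/r$ with $\gamma\in L^1_{\rm loc}[0,T)$. The energy, Hardy and Gronwall inequalities give $w=0$. \qed

\appendix

\section{Slowly decaying modes}

\begin{prop}\label{modes}
For each index $a$ there is a sequence of pairs $\bff_{a,n}\in C_c^\infty(\R^d)$ that is bounded in $\cB_1$, tends to $0$ in $\cB_q$ for every $q>1$, and satisfies $\Pi_0\bff_{a,n}\to\bg_a$ and $\Pi_1\bff_{a,n}\to0$.
\end{prop}

\begin{proof}
Let $g=g_a$ and $-\frac14\leq\lambda<0$. The function $e^{\lambda\tau}u(y)$ solves the linearized equation if and only if
\[
L_\lambda u:=-\sum_{j,k}(\delta_{jk}-y_jy_k)\partial_j\partial_ku+2(\lambda+1)y\cdot\nabla u+\lambda(\lambda+1)u+K_0u=0 .
\]
We look for a solution $u_\lambda=g-f$. Since $L_0g=0$, this requires
\begin{equation}\label{feq}
L_\lambda f=\lambda\big(2y\cdot\nabla g+(\lambda+1)g\big).
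\end{equation}

\emph{Step 1: Construction.} On a sufficiently small ball $\B_{r_0}$, the Dirichlet problem for $L_\lambda$ is coercive, uniformly in $\lambda$, by Poincar\'e's inequality. The solution of \eqref{feq} with zero boundary values is $O(|\lambda|)$ in every $C^N(\overline{\B_{r_0}})$. By uniqueness, $E_if=0$ for $i>i_0$.

Thus $w(\rho):=f(\rho\,\cdot)$ takes values in a fixed finite-dimensional space of functions on $\Sph^{d-1}$. By \eqref{K}, $K_0$ contains no radial derivative. So \eqref{feq} is a system of ordinary differential equations
\[
(1-\rho^2)w''+\Big(\frac{d-1}\rho-2(\lambda+1)\rho\Big)w'=M(\rho,\lambda)w+\lambda\,m(\rho,\lambda),
\]
where $M$ and $m$ are smooth up to $\rho=1$. We use it to continue $f$ to the open ball $\B$.

\emph{Step 2: Behavior at the boundary.} Put $\xi:=1-\rho$ and $\nu:=s+|\lambda|$, and regard $w$ as a function of $\xi$. Divide the system by $1+\rho$ and differentiate $d-1$ times. This gives
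\[
\xi w^{(d+1)}+(d-\nu)w^{(d)}=O\Big(\xi|w^{(d)}|+\sum_{j<d}|w^{(j)}|+|\lambda|\Big).
\]
Let $\omega:=\xi^{d-\nu}w^{(d)}$ and $\omega^*(\xi):=\sup_{\xi\leq\xi'\leq1-r_0}|\omega(\xi')|$. Since $d-\nu-1\geq\frac34$, integration gives
\[
\sum_{j<d}|w^{(j)}(\xi)|\lesssim|\lambda|+\omega^*(\xi)\,\xi^{\nu-d+1}.
\]
Hence $|\omega'|\lesssim\omega^*+|\lambda|$, and Gronwall's inequality yields
\[
|w^{(d)}(\xi)|\lesssim|\lambda|\,\xi^{\nu-d},
\]
uniformly in $\lambda$.

\emph{Step 3: Besov norms.} For small $\varepsilon>0$, replace $w$ on $\xi<\varepsilon$ by its Taylor polynomial of degree $d-1$ at $\xi=\varepsilon$. The modified function has $H^d(\B)$ norm $O(|\lambda|\varepsilon^{\nu+1/2-d})$. It differs from $f$ by $O(|\lambda|\varepsilon^{\nu+1/2})$ in $L^2(\B)$. Since $\nu+\frac12=\frac d2+|\lambda|$, real interpolation gives
\[
\|f\|_{B^{d/2+|\lambda|}_{2,\infty}(\B)}\lesssim|\lambda|,
\]
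uniformly in $\lambda$.

Let $\bu_\lambda:=(u_\lambda,\lambda u_\lambda+y\cdot\nabla u_\lambda)$. Then $\bg_a-\bu_\lambda=(f,\,y\cdot\nabla f-\lambda u_\lambda)$, and therefore
\[
\|\bg_a-\bu_\lambda\|_{\cB_q(\B)}\lesssim|\lambda|\,\big\|(2^{-|\lambda|k})_{k\geq0}\big\|_{\ell^q}\lesssim|\lambda|^{1-1/q}.
\]

\emph{Step 4: The projections.} By finite speed of propagation, $\bS(\tau)\bu_\lambda=e^{\lambda\tau}\bu_\lambda$. The operator $\bS(\tau)$ is bounded on $\cB_1(\B)$ by interpolation. By density, $\Pi_j\bS(\tau)=e^{j\tau}\Pi_j$ on this space for $j=0,1$. Since $\lambda<0$, it follows that $\Pi_0\bu_\lambda=\Pi_1\bu_\lambda=0$.

Finally, take $\lambda=-1/n$ with $n\geq4$. Approximate $\bg_a-\bu_\lambda$ within $1/n$ in $\cB_1(\B)$ by a pair that is smooth on $\overline\B$, and apply $\cE$.
\end{proof}

\section{Uniqueness and regularity of strong solutions}

\begin{lemma}\label{local}
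Two strong solutions in a cone with the same data coincide. A strong solution with smooth data is smooth.
\end{lemma}

\begin{proof}
Let $z_0$ be a point of the cone. After a rotation of the target we have $U(z_0)=e$. Near $z_0$ we can then write $U=V(\phi)$, where
\begin{equation}\label{flat}
\Box\phi=-\Q(V,V)\phi .
\end{equation}

We first show that $\phi$ agrees near $z_0$ with an element of $F_1$ of arbitrarily small norm. After multiplying by a cutoff, we may assume that $\phi\in F_1$ has compact support and $\Box\phi\in L^\infty L^{d/2}$. For large $l$, the norm $\|P_{>l}\phi\|_{F_1}$ is small. Since $\phi(z_0)=0$, the number $P_{\leq l}\phi(z_0)$ is small as well. All spatial derivatives of $\nabla_{t,x}P_{\leq l}\phi$ and $\Box P_{\leq l}\phi$ are bounded. Let $\zeta_\varrho$ be a cutoff to the spacetime ball of radius $\varrho$ about $z_0$. Lemma \ref{S}(1) and scaling give
\[
\|\zeta_\varrho\|_{F_1}\lesssim1,\qquad\big\|\zeta_\varrho\big(P_{\leq l}\phi-P_{\leq l}\phi(z_0)\big)\big\|_{F_1}=O_l(\varrho).
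\]
This proves the claim.

Let $\mathcal K$ be a backward cone contained in such a neighborhood. By finite speed of propagation, Theorem \ref{CHthm} also holds for the quotient norm of restrictions to $\mathcal K$. Hence two small solutions of \eqref{flat} with the same data on the base of $\mathcal K$ agree in $\mathcal K$.

Suppose now that the data are smooth near the base of $\mathcal K$. Away from the base, replace them by a frequency truncation, using a cutoff function. This gives small data on $\R^d$ all of whose derivatives lie in the homogeneous version of $\cB_1$. By Theorem \ref{CHthm}, the small-data solution map for \eqref{flat} is analytic, and it commutes with translations. So all spatial derivatives of the corresponding solution lie in $F_1$, and the equation gives smoothness in $t$. By the previous paragraph, this solution equals $\phi$ in $\mathcal K$.

Finally, fix a compact backward subcone, and let $t_0$ be the supremum of the times up to which the assertion holds in it. Cover the slice $t=t_0$ by finitely many neighborhoods as above. Then use cones $\mathcal K$ based slightly before $t_0$, or at $t=0$ if $t_0=0$. This extends the assertion beyond $t_0$, so it holds in the whole subcone.
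\end{proof}

\end{document}
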